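\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Eq}{\mathsf{E}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Ring blow-up solutions]{Construction of ring blow-up solutions for mass-supercritical Zakharov--Kuznetsov equations}
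\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the Zakharov--Kuznetsov equation
\begin{equation*}
\partial_t u+\partial_{x_1}(\Delta u+u^p)=0,\quad x\in\R^d,
\end{equation*}
that blow up in finite time, for $p=3$, $d\ge3$ and for $p=2$, $d\ge5$. These are all the mass-supercritical dimensions of the modified and of the classical equation. The solutions concentrate on a sphere, which is a circle for the modified equation in $\R^3$. The radius of the sphere has a positive limit, its center escapes to infinity logarithmically, and the $L^2$ norm of the gradient grows like $(T-t)^{-1/2}$. This rate is selected by the curvature of the sphere. The proof builds on the expansion of the blow-up profile in powers of the scaling parameter used by Lan and Yuan~\cite{LY} for the 2D critical equation. It involves no numerical computation.
\end{abstract}

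\maketitle

\section{Introduction}
\subsection{Main result}
This article concerns the formation of singularities for the Zakharov--Kuznetsov (ZK) equation
\begin{equation}\label{CP}
\Eq(u):=\partial_t u+\partial_{x_1}(\Delta u+u^p)=0,\quad (t,x)\in\R\times\R^d,\quad p\in\{2,3\}.
\end{equation}
The case $p=2$ was derived in~\cite{ZK} for ion-acoustic waves in a magnetized plasma. The case $p=3$ is the modified ZK equation. By the classical energy method, the Cauchy problem is locally well-posed in $H^m(\R^d)$ for $m>\frac d2+1$. A solution with data in $H^\infty=\bigcap_mH^m$ stays in $H^\infty$ as long as one of these norms is bounded.

The flow preserves the mass and the energy,
\begin{equation*}
\int_{\R^d}u^2\,\dd x\quad\mbox{and}\quad\int_{\R^d}\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big)\dd x.
\end{equation*}
Set
\begin{equation*}
n=\frac{4}{p-1},\quad\mbox{so that}\quad n=2\ \mbox{ if }p=3,\qquad n=4\ \mbox{ if }p=2.
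\end{equation*}
The symmetry $u\mapsto\lambda^{-n/2}u(\lambda^{-3}t,\lambda^{-1}x)$ multiplies the mass by $\lambda^{d-n}$. Thus~\eqref{CP} is \emph{mass-critical} for $d=n$ and \emph{mass-supercritical} for $d>n$. We denote by $Q$ the ground state in the critical dimension, that is, the positive radial $H^1$ solution of
\begin{equation*}
-\Delta Q+Q-Q^p=0\quad\mbox{on}\ \R^n.
\end{equation*}

Large solutions are expected to blow up when $d\ge n$. In contrast with the nonlinear Schr\"odinger (NLS) equation, no convexity argument is known that forces a singularity in finite time. Such singularities have been obtained in the critical case $(p,d)=(3,2)$, see~\S\ref{SS:ZK}. We know of no published proof of finite time blow-up in a supercritical case, in particular for the modified equation in the physical space $\R^3$.

We treat all supercritical dimensions. Let $d=n+k$ with $k\ge1$, and write
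\begin{equation*}
x=(x_1,x'),\quad x'=(\bar x,x'')\in\R^{n-2}\times\R^{k+1},\quad r=|x''|.
\end{equation*}
The variable $\bar x$ is absent if $p=3$. A function on $\R^d$ is called \emph{symmetric} if it depends only on $(x_1,\bar x,r)$ and is even in $\bar x$.

\begin{theorem}\label{thm:main}
Let $p=3$ and $d\ge3$, or let $p=2$ and $d\ge5$. There exist $T_0<0$, a symmetric solution $u\in C^\infty([T_0,0);H^\infty(\R^d))$ of~\eqref{CP} and $u^*\in L^2(\R^d)$ such that
\begin{equation*}
u(t)-\frac{1}{\lambda^{n/2}(t)}Q\left(\frac{x_1-X(t)}{\lambda(t)},\frac{\bar x}{\lambda(t)},\frac{r-R(t)}{\lambda(t)}\right)\to u^*\quad\mbox{in}\ L^2(\R^d)\ \mbox{as}\ t\uparrow0.
\end{equation*}
With the constants $\kappa,\gamma>0$ given in~\eqref{def:const}, the parameters satisfy
\begin{equation}\label{equ:laws}
\lambda(t)\sim\sqrt{2\kappa|t|},\quad X(t)\sim\frac1{2\kappa}\log\frac1{|t|},\quad R(t)-1\sim\frac\gamma\kappa\lambda(t)\quad\mbox{as}\ t\uparrow0.
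\end{equation}
The solution blows up at $t=0$, with
\begin{equation*}
\|\nabla u(t)\|_{L^2}\sim\frac{|\mathbb S^k|^{1/2}\|\nabla Q\|_{L^2}}{\sqrt{2\kappa|t|}}\quad\mbox{and}\quad\|u(t)\|_{L^\infty}\sim\frac{Q(0)}{(2\kappa|t|)^{1/(p-1)}}.
\end{equation*}
\end{theorem}

\begin{remark}
For $y=(y_1,y')\in\R\times\R^{n-1}$, let $\Lambda=\frac n2+y\cdot\nabla$, $L_\perp=1-\Delta_{y'}$ and
\begin{equation*}
F(y')=\int_\R\Lambda Q\,\dd y_1,\qquad G(y')=\int_\R\partial_{y_n}Q\,\dd y_1.
\end{equation*}
Neither function is zero, since $\int F=-\frac n2\int Q$ and $\int y_nG=-\int Q$. The constants are
\begin{equation}\label{def:const}
\theta=\frac{2(L_\perp^{-1}F,F)}{\|F\|_{L^2}^2},\quad
\gamma=\frac{k\|Q\|_{L^2}^2}{\|G\|_{L^2}^2},\quad
\kappa^2=\frac{2\gamma^2\big(\|G\|_{L^2}^2-(L_\perp^{-1}G,G)\big)}{(\theta-1)\|F\|_{L^2}^2}.
\end{equation}
For $n=2$, $\theta$ is the constant of Chen--Lan--Yuan~\cite{CLY}, who found numerically that $\theta\approx1.66$. We only need $\theta>1$, and we prove this by hand for $n=2$ and $n=4$.
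\end{remark}

\begin{remark}
By scaling, the limiting radius can be any positive number, and the mass can be arbitrarily small. The theorem includes the energy-critical cases $(p,d)=(3,4)$ and $(2,6)$, and all energy-supercritical ones.
\end{remark}

\begin{remark}
The formal system~\eqref{equ:ODE} below suggests that this regime is stable under symmetric perturbations. We do not prove any stability statement.
\end{remark}

\subsection{Singularity formation for the ZK equation}\label{SS:ZK}
For the 2D cubic equation, Farah--Holmer--Roudenko--Yang~\cite{FHRY} proved that negative energy solutions with mass slightly above that of $Q$ blow up in finite or infinite time. Chen--Lan--Yuan~\cite{CLY} and, independently, Bozgan--Ghoul--Masmoudi--Yang~\cite{BGMY} described the flow near $Q$. They obtained a stable finite time blow-up with $\lambda(t)$ of order $(T-t)^{1/(3-\theta)}$. At the threshold mass there is no blow-up in $H^1$, see~\cite{CLY2}, but Lan--Yuan~\cite{LY} constructed a blow-up solution in $H^{7/9}$. These works use a spectral property of a virial operator that was verified numerically in~\cite{FHRY}; see also~\cite{HR2}. We refer to~\cite{Inf} for further work on blow-up rates for this equation, and to~\cite{KRS2} for simulations of the 3D critical equation.

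For the supercritical equations, local well-posedness at low regularity and global existence for small data are due to Gr\"unrock~\cite{Gr} and Kinoshita~\cite{Kin} for $p=3$, and to Herr--Kinoshita~\cite{HK1,HK2} for $p=2$. Instability of supercritical solitons is studied in~\cite{dB,FHR}. Finite time blow-up for supercritical powers in the plane was conjectured in~\cite{KRS1} on the basis of simulations.

\subsection{Comparison with NLS and gKdV equations}
The idea of placing a mass-critical bubble on a sphere to produce a supercritical singularity is due to Rapha\"el~\cite{Ra}, for the quintic NLS equation in the plane. It was extended to higher dimensions by Rapha\"el--Szeftel~\cite{RS}, and to the 3D cubic NLS equation by Holmer--Roudenko~\cite{HR1} and Zwiers~\cite{Zw}. In these works the curvature of the sphere is negligible, and the bubble keeps the log-log rate of the critical problem. Collapsing rings were constructed in~\cite{MRS}.

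For~\eqref{CP} the curvature is not negligible. In rescaled variables it has size $\lambda$, whereas the stable critical regime is driven by a quantity of size $\lambda^\theta\ll\lambda$. As a result the rate in Theorem~\ref{thm:main} differs from the stable critical one, and its exponent does not depend on $\theta$.

For the generalized Korteweg--de Vries (gKdV) equation, critical blow-up was established and described in~\cite{MM,MMR}. Self-similar blow-up for slightly supercritical powers was obtained in~\cite{Koch,Lan}. Martel--Pilod~\cite{MP2} constructed a critical blow-up at a finite point by expanding the profile in powers of the scaling parameter, and their work inspired~\cite{LY}.

\subsection{Roadmap of the proof}
Given functions $(\lambda,X,R)$ with $X_t=\lambda^{-2}$, we set
\begin{equation*}
\frac{\dd s}{\dd t}=\frac1{\lambda^3},\quad y=(y_1,\bar y,y_n)=\frac{(x_1-X,\bar x,r-R)}{\lambda},\quad b=-\frac{\lambda_s}\lambda,\quad a=-\frac{R_s}\lambda.
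\end{equation*}
To a symmetric function $u$ we associate $\widetilde u(s,y)=\lambda^{n/2}u(t,x)$. Then $\lambda^3\widetilde{\Eq(u)}=\cE(\widetilde u)$, where $r=R+\lambda y_n$ and
\begin{equation}\label{equ:rescal}
\begin{gathered}
\cE(W)=\cD W+\partial_{y_1}\big(\widetilde\Delta W-W+W^p\big),\\
\cD=\partial_s+b\Lambda+a\partial_{y_n},\qquad\widetilde\Delta=\Delta_y+\frac{k\lambda}{r}\partial_{y_n}.
\end{gathered}
\end{equation}

We start from the main idea of~\cite{LY,MP2}. The profile is expanded in powers of $\lambda$, with correctors that grow polynomially as $y_1\to-\infty$. Their solvability conditions determine the law of $\lambda$, and the expansion is cut off at a distance where it is still asymptotic. Here the first two conditions read, to leading order,
\begin{equation}\label{equ:ODE}
a=\gamma\lambda,\qquad b_s+\theta b^2=(\theta-1)\kappa^2\lambda^2.
\end{equation}
The ring drifts towards the axis, and this drift acts as a source in the equation of $b$. The solution $b=\kappa\lambda$ leads to~\eqref{equ:laws}.

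Two new difficulties arise. First, the tail left behind by the bubble is not small in $H^1$, and the equation is supercritical near the axis. We therefore compute the tail by solving an auxiliary equation \emph{forward} in time, using that it varies much more slowly in $x_1$ than in $x'$. Away from the ring it is smooth up to $t=0$, which we show by successive localizations in the spirit of~\cite{RS}. Section~\ref{S:Profile} thus gives an approximate solution whose error is smaller than every power of $\lambda$.

Second, we must control the linearized flow without a virial spectral property. Since the error is so small, a bound with any polynomial loss is enough, as in~\cite{KST}. We prove such a bound in Sections~\ref{S:Modula} and~\ref{S:Energy}, using only the classical properties of the linearized operator. The primitives and polynomial weights used there come from~\cite{MM,MMR}; see also~\cite{MP1}. In Section~\ref{S:End} we solve~\eqref{CP} \emph{backward} from a sequence of times tending to $0$ and pass to the limit, following the scheme of~\cite{Merle}.

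\subsection{Notation and conventions}
All functions of $y\in\R^n$ are real and even in $\bar y$, and $\cS$ is the space of such Schwartz functions. We write $\partial_j=\partial_{y_j}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The scalar product of $L^2(\R^n)$ or $L^2(\R^{n-1})$ is $(\cdot,\cdot)$. We set
\begin{equation*}
L=-\Delta+1-pQ^{p-1},\qquad Ig(y)=-\int_{y_1}^\infty g(y_1',y')\,\dd y_1',\qquad\tau=-\log\lambda,\qquad\delta=\frac1{10}.
\end{equation*}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Let $z=(\bar x,r-1)$ and
\begin{equation*}
\eta_0=\chi(1-16|z|),\qquad\eta_1=\chi(1-4|z|).
\end{equation*}
We also use
\begin{equation*}
\xi=\lambda^{-\delta}(x_1-X)=\lambda^{1-\delta}y_1\quad\mbox{and}\quad\Gamma=(\lambda^\delta\partial_{x_1},\lambda\nabla_{x'}).
\end{equation*}
A function of $(t,x)$ is \emph{negligible} if its $H^m$ norm is $O(\lambda^N)$ for all $m$ and $N$. Implied constants may depend on the order of differentiation and on exponents such as $N$, but never on time.

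\section{Blow-up profile}\label{S:Profile}
\subsection{The linearized operator}
The following facts are classical, see~\cite{Kwong,Wei}.

\begin{proposition}\label{prop:L}
The ground state $Q$ is unique and belongs to $\cS$. Moreover:
\begin{enumerate}
\item \emph{Identities.} $L\nabla Q=0$, $L\Lambda Q=-2Q$, $(\Lambda Q,Q)=0$, $(\Lambda Q,Q^p)>0$ and $\|Q\|_{L^2}^2=2\|\partial_nQ\|_{L^2}^2$.
\item \emph{Coercivity.} There is $c>0$ such that, for all $f\in H^1(\R^n)$ even in $\bar y$,
\begin{equation*}
(Lf,f)\ge c\|f\|_{H^1}^2-c^{-1}\big((f,Q^p)^2+(f,\partial_1Q)^2+(f,\partial_nQ)^2\big).
\end{equation*}
\item \emph{Inversion.} $L$ is a bijection of $\{f\in\cS:(f,\partial_1Q)=(f,\partial_nQ)=0\}$.
\end{enumerate}
\end{proposition}

The next lemma shows that $\kappa$ is well defined. It is proved in Appendix~\ref{App}.

\begin{lemma}\label{le:theta}
For $n=2$ and $n=4$, we have $\theta>1$.
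\end{lemma}

The correctors belong to the following variant of the spaces used in~\cite{LY}.

\begin{definition}
For $l\ge0$, $\cZ_l$ is the space of functions $(1-\chi(y_1))\pi+g$, where $g\in\cS$ and $\pi$ is a polynomial in $y_1$ of degree at most $l$ whose coefficients are Schwartz functions of $y'$. We call $\pi$ the polynomial part. We set $\cZ_{-1}=\cS$.
\end{definition}

The operator $I$ maps $\cZ_l$ to $\cZ_{l+1}$, and $\partial_1I$ is the identity. For $g\in\cS$,
\begin{equation}\label{equ:Igg}
(Ig,g)=-\frac12\Big\|\int_\R g\,\dd y_1\Big\|_{L^2}^2.
\end{equation}

\begin{lemma}\label{le:solve}
Let $l\ge-1$ and $g\in\cZ_l$ with $(g,Q)=0$. There exist $c\in\R$ and $f\in\cZ_{l+1}$ such that
\begin{equation*}
\partial_1Lf=g+c\,\partial_nQ,\qquad c=2(Ig,\partial_nQ)/\|G\|_{L^2}^2.
\end{equation*}
If $g$ is even or odd in $y_n$, then $f$ can be taken with the same parity.
\end{lemma}

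\begin{proof}
Let $h=I(g+c\partial_nQ)$, with $c$ as stated. Then $(h,\partial_1Q)=-(g,Q)=0$, and $(h,\partial_nQ)=0$ by~\eqref{equ:Igg}. Let $\pi_h$ be the polynomial part of $h$. The finite sum $\pi=\sum_{i\ge0}\partial_1^{2i}L_\perp^{-i-1}\pi_h$ solves $(1-\Delta)\pi=\pi_h$. Hence $h-L((1-\chi)\pi)$ belongs to $\cS$, and it is orthogonal to $\partial_1Q$ and $\partial_nQ$. By Proposition~\ref{prop:L} it equals $Lf_0$ for some $f_0\in\cS$. We take $f=(1-\chi)\pi+f_0$. Each step respects the parity in $y_n$, since $c=0$ when $g$ is even.
\end{proof}

We apply the lemma to $g=\Lambda Q$ and to $g=k\partial_1\partial_nQ$. In the second case $c=2k\|\partial_nQ\|_{L^2}^2/\|G\|_{L^2}^2=\gamma$. We obtain $P,P_*\in\cZ_0$, respectively even and odd in $y_n$, with
\begin{equation}\label{def:P}
\partial_1LP=\Lambda Q,\qquad\partial_1LP_*=k\partial_1\partial_nQ+\gamma\partial_nQ.
\end{equation}
For $f\in\cZ_0$, let $f^-$ be its limit as $y_1\to-\infty$. Integrating~\eqref{def:P} in $y_1$ gives
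\begin{equation}\label{equ:limits}
L_\perp P^-=-F,\qquad L_\perp P_*^-=-\gamma G.
\end{equation}

\begin{lemma}\label{le:flux}
Let $\mathsf q(f)=\frac{p(p-1)}2\big(\partial_1(Q^{p-2}f^2),Q\big)$. For all $f\in\cZ_0$,
\begin{equation}\label{equ:flux}
\mathsf q(f)-(f,\partial_1Lf)=\frac12(L_\perp f^-,f^-).
\end{equation}
Moreover,
\begin{equation}\label{equ:PQ}
(P,Q)=\frac14\|F\|_{L^2}^2\quad\mbox{and}\quad(\Lambda P,Q)+\mathsf q(P)=\theta(P,Q).
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_1f\in\cS$, we have $(f,\partial_1^3f)=0$, and so
\begin{equation*}
-(f,\partial_1(1-\Delta)f)=-\frac12\int\partial_1\big(f^2+|\nabla_{y'}f|^2\big)\dd y=\frac12(L_\perp f^-,f^-).
\end{equation*}
Also $(f,\partial_1(pQ^{p-1}f))=\frac p2\int f^2\partial_1(Q^{p-1})=-\mathsf q(f)$. This proves~\eqref{equ:flux}. Next, $(P,Q)=-\frac12(LP,\Lambda Q)=-\frac12(I\Lambda Q,\Lambda Q)$, and we use~\eqref{equ:Igg}. The last identity is~\eqref{equ:flux} for $f=P$, combined with~\eqref{equ:limits}.
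\end{proof}

\subsection{Construction of the blow-up profile}
We work with formal series $\sum_j\lambda^jf_j$ whose coefficients are polynomials in $\tau$. Here $\partial_\tau(\lambda^jf_j)=\lambda^j(\partial_\tau-j)f_j$ and $\partial_s=b\partial_\tau$. We look for
\begin{equation}\label{equ:series}
b=\sum_{j\ge1}\lambda^jb_j,\quad a=\sum_{j\ge1}\lambda^ja_j,\quad R=1+\sum_{j\ge1}\lambda^jR_j,\quad W_{\rm f}=Q+\sum_{j\ge1}\lambda^jV_j.
\end{equation}
When $b_1$ is a nonzero constant, the relation $R_\tau=-\lambda a/b$ determines $R_j$ from $(a_i,b_i)_{i\le j}$, because $\partial_\tau-j$ is invertible on polynomials.

\begin{proposition}\label{prop:formal}
There exist $b_j,a_j\in\R[\tau]$ and $V_j\in\cZ_{j-1}[\tau]$ such that $\cE(W_{\rm f})=0$ as a formal series. The first terms are
\begin{equation*}
b_1=\kappa,\quad a_1=\gamma,\quad R_1=\gamma/\kappa,\quad V_1=\kappa P+P_*,\quad V_2=V_2^0+b_2P,
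\end{equation*}
where $V_2^0\in\cZ_1$ does not depend on $\tau$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Structure of the equation. Expanding $1/r$ in~\eqref{equ:rescal}, we find
\begin{equation*}
\cE(W_{\rm f})=\sum_{j\ge1}\lambda^j\big(b_j\Lambda Q+a_j\partial_nQ-\partial_1LV_j+E_j\big),
\end{equation*}
where $E_j$ depends only on $(b_i,a_i,V_i)_{i<j}$. If $V_i\in\cZ_{i-1}[\tau]$ for $i<j$, then $E_j\in\cZ_{j-2}[\tau]$. Indeed, the linear terms of $E_j$ involve only $Q$ and $V_i$ with $i\le j-1$. A nonlinear term either contains a factor $Q$, or is a product of at least two correctors whose indices add up to $j$.

Since $E_1=k\partial_1\partial_nQ$, the stated choice of $(b_1,a_1,V_1)$ cancels the term of order one.

\smallskip
\textbf{Step 2.} The choice of $\kappa$. We claim that $(E_2,Q)=0$. We have
\begin{equation*}
\begin{aligned}
E_2&=\kappa(\Lambda-1)V_1+\gamma\partial_nV_1+k\partial_1\partial_nV_1\\
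&\quad-k(R_1+y_n)\partial_1\partial_nQ+\tfrac{p(p-1)}2\partial_1(Q^{p-2}V_1^2).
\end{aligned}
\end{equation*}
The fourth term is odd in $y_1$. Integrating by parts in the first three terms and using $\partial_1LV_1=\kappa\Lambda Q+\gamma\partial_nQ+k\partial_1\partial_nQ$, we get
\begin{equation*}
(E_2,Q)=-\kappa^2(P,Q)+\mathsf q(V_1)-(V_1,\partial_1LV_1)+2k(V_1,\partial_1\partial_nQ).
\end{equation*}
By~\eqref{equ:limits}, \eqref{equ:flux} and parity in $y_n$,
\begin{equation*}
\mathsf q(V_1)-(V_1,\partial_1LV_1)=\frac{\kappa^2}2(L_\perp^{-1}F,F)+\frac{\gamma^2}2(L_\perp^{-1}G,G).
\end{equation*}
Since $L(y_n\partial_1Q)=-2\partial_1\partial_nQ$, we also have
\begin{equation*}
2k(V_1,\partial_1\partial_nQ)=k(\partial_1LV_1,y_nQ)=-\frac{k\gamma}2\|Q\|_{L^2}^2=-\frac{\gamma^2}2\|G\|_{L^2}^2.
\end{equation*}
Therefore
\begin{equation*}
(E_2,Q)=\frac{\kappa^2}4(\theta-1)\|F\|_{L^2}^2-\frac{\gamma^2}2\big(\|G\|_{L^2}^2-(L_\perp^{-1}G,G)\big),
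\end{equation*}
and this vanishes by~\eqref{def:const}.

\smallskip
\textbf{Step 3.} Induction. Let $j\ge2$. Suppose that the terms of index less than $j$ are chosen and that $(E_j,Q)=0$. Applying Lemma~\ref{le:solve} to each power of $\tau$, we find $a_j$ and $V_j^0\in\cZ_{j-1}[\tau]$ with $\partial_1LV_j^0=E_j+a_j\partial_nQ$. For any $b_j$, the choice $V_j=V_j^0+b_jP$ cancels the term of order $j$. The terms of $E_{j+1}$ that depend on $b_j$ are
\begin{equation*}
\begin{aligned}
&\kappa(\partial_\tau-j+\Lambda)(b_jP)+b_j(\Lambda-1)V_1+p(p-1)b_j\partial_1(Q^{p-2}V_1P)\\
&\quad+b_j(\gamma\partial_n+k\partial_1\partial_n)P-kR_j\partial_1\partial_nQ.
\end{aligned}
\end{equation*}
The second line and the terms containing $P_*$ are odd in $y_n$. By~\eqref{equ:PQ},
\begin{equation*}
(E_{j+1},Q)=\kappa(P,Q)(\partial_\tau+2\theta-j-1)b_j+\pi_j,
\end{equation*}
where $\pi_j\in\R[\tau]$ is independent of $b_j$. The operator $\partial_\tau+c$ maps $\R[\tau]$ onto itself for every real $c$. We can thus choose $b_j$ so that $(E_{j+1},Q)=0$. Finally, $V_2^0$ is independent of $\tau$ because $E_2$ is.
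\end{proof}

We now sum these series. By Borel's procedure, there are smooth functions $b(\tau)$ and $a(\tau)$ having the asymptotic expansions~\eqref{equ:series} as $\tau\to\infty$, together with all their derivatives. For large $\tau$ we define
\begin{equation*}
t=-\int_\tau^\infty\frac{\lambda^3}b\,\dd\tau',\quad R=1+\int_\tau^\infty\frac{\lambda a}b\,\dd\tau',\quad X=\frac\tau\kappa-\int_\tau^\infty\Big(\frac\lambda b-\frac1\kappa\Big)\dd\tau'.
\end{equation*}
These parameters are fixed from now on, and we regard them as functions of $t$, $s$ or $\tau$. They satisfy $X_t=\lambda^{-2}$ and~\eqref{equ:laws}, and $R$ has the expansion~\eqref{equ:series}. Note that
\begin{equation}\label{equ:dt}
b=\kappa\lambda+O(\lambda^{3/2}),\qquad e^{-\kappa X}\sim\lambda,\qquad\lambda_t\sim-\kappa/\lambda.
\end{equation}
In particular, $\lambda^{-c}$ is integrable in $t$ near $0$ when $c<2$.

For a function defined on $\{\xi\ge-5\}$, we write $f=\cO(\lambda^\nu)$ if, for all $l,\alpha,N$,
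\begin{equation*}
|\partial_\tau^l\partial_y^\alpha f|\lesssim\lambda^\nu\Big(\langle y\rangle^{-N}+\lambda^{(1-\delta)\alpha_1}\langle y'\rangle^{-N}\mathbf 1_{y_1\le0}\Big).
\end{equation*}
This class is stable under $\partial_\tau$, $\nabla$, $\Lambda$, and under multiplication by $y_n$ or $\chi(\xi+4)$. Exponents add under products. Since $y_1\ge-5\lambda^{\delta-1}$ in this region, we have $\lambda V_1=\cO(\lambda)$ and $\lambda^jV_j=\cO(\lambda^\nu)$ for every $\nu<1+(j-1)\delta$. Hence, if $\tau_j\to\infty$ fast enough, the locally finite sum $V=\sum_j\chi(\tau-\tau_j)\lambda^jV_j$ satisfies
\begin{equation}\label{equ:Borel}
V-\sum_{j=1}^J\lambda^jV_j=\cO(\lambda^{1+J\delta/2})\quad\mbox{for all}\ J\ge0.
\end{equation}
We define the blow-up profile $U_0$ by
\begin{equation*}
\widetilde U_0=\chi(\xi+4)\,\eta_0\,(Q+V).
\end{equation*}
It is smooth, symmetric and supported in $|z|\le\frac18$. We also set
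\begin{equation*}
U_1=(1-\chi(\xi+1))U_0,\qquad S=-(1-\chi(\xi+3))\Eq(U_0),\qquad\varrho=\lambda^{-\frac{n-1+\delta}2}.
\end{equation*}
Thus $U_1=U_0$ for $\xi\le-2$, and $S$ is supported in $-5\le\xi\le-3$. In both cases $p=2$ and $p=3$,
\begin{equation}\label{equ:rho}
\lambda^{-\delta}\varrho^{p-1}\le\lambda^{-\frac32(1+\delta)}\le\lambda^{-5/3}.
\end{equation}

\begin{lemma}\label{le:U0}
The function $\Eq(U_0)+S$ is negligible. For every $c>0$, the functions $U_1$ and $S$ are negligible on $\{|z|\ge c\}$. For all $\alpha$,
\begin{equation*}
\begin{gathered}
|\Gamma^\alpha U_0|\lesssim\varrho+\lambda^{-\frac n2-|\alpha|}\langle y_1\rangle^{-2},\qquad|\Gamma^\alpha U_1|\lesssim\varrho,\\
|S|\lesssim\lambda^{-1-\delta-\frac n2},\qquad\|\Gamma^\alpha S\|_{L^2}\lesssim\lambda^{-5/3}.
\end{gathered}
\end{equation*}
\end{lemma}

\begin{proof}
On $\{|z|\ge c\}$ we have $|y'|\gtrsim\lambda^{-1}$. This gives the second assertion, and shows that the cut-off $\eta_0$ only creates errors $\cO(\lambda^N)$ for all $N$.

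In $\cE(\eta_0(Q+V))$, replace $V$, $b$, $a$ and $\lambda/r$ by their expansions up to order $J$. This changes the result by $\cO(\lambda^{J\delta/2})$. By Proposition~\ref{prop:formal}, what remains is a finite sum of terms in $\lambda^j\cZ_{j-2}[\tau]$ with $j>J$, and these are also $\cO(\lambda^{J\delta/2})$. Since $J$ is arbitrary, $\Eq(U_0)$ is negligible on $\{\xi\ge-4\}$. This is the first assertion.

We have $V=\cO(\lambda)$ and $\Gamma_1=\lambda^{\delta-1}\partial_1$, and $\lambda^{1-n/2}\le\varrho$. The bounds on $U_0$ and $U_1$ follow, since $|y_1|\ge\lambda^{\delta-1}$ on the support of $U_1$. On $\{-5\le\xi\le-3\}$, the operator $\cD$ gains a factor $\lambda$ and $\partial_1$ gains a factor $\lambda^{1-\delta}$. Hence
\begin{equation*}
|\Gamma^\alpha S|\lesssim\lambda^{-3-\frac n2}\lambda^{2-\delta}\langle y'\rangle^{-N}.
\end{equation*}
The support of $S$ has length $2\lambda^{\delta-1}$ in $y_1$. Thus $\|\Gamma^\alpha S\|_{L^2}\lesssim\lambda^{-(3+\delta)/2}$.
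\end{proof}

\subsection{Refined blow-up profile}
We remove the error $S$ by adding the radiation that it generates.

\begin{proposition}\label{prop:U}
There exist $t_0<0$ and symmetric functions
\begin{equation*}
w\in C^\infty([t_0,0);H^\infty),\qquad v\in C^\infty([t_0,0];H^\infty),
\end{equation*}
such that $U=U_0+w+v$ has a negligible error $\Eq(U)$. In addition:
\begin{enumerate}
\item For all $\alpha$, $\|\Gamma^\alpha w\|_{L^2}\lesssim1$ and $\|\Gamma^\alpha w\|_{L^\infty}\lesssim\varrho$. Also $\|\partial_tw\|_{L^\infty}\lesssim\lambda^{-2-\delta}\varrho$.
\item $w(t)$ converges in $L^2$ as $t\uparrow0$, and $w$ is negligible on $\{\xi\ge-2\}$.
\item $v(0)=0$, and $v$ vanishes for $|z|\le\frac14$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Definition of $w$. Let $w$ be the solution of
\begin{equation}\label{equ:w}
\partial_tw+\partial_{x_1}\Big(\Delta w+\eta_1\big((U_1+w)^p-U_1^p\big)\Big)=S,\qquad w(t_0)=0.
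\end{equation}
By the energy method it exists locally in $H^\infty$, and it is symmetric by uniqueness. Set $\tn{w}_m^2=\sum_{|\alpha|\le m}\|\Gamma^\alpha w\|_{L^2}^2$. Away from the axis, $w$ is a function of the $n\le4$ variables $(x_1,z)$. The Sobolev inequality in the variables $(\lambda^{-\delta}x_1,\lambda^{-1}z)$ gives
\begin{equation}\label{est:Sob}
|\Gamma^\alpha w|\lesssim\varrho\,\tn{w}_{|\alpha|+3}\quad\mbox{for}\ |z|\le\tfrac34.
\end{equation}

Let $m\ge8$ and $|\alpha|\le m$. We apply $\Gamma^\alpha$ to~\eqref{equ:w} and multiply by $\Gamma^\alpha w$. The term coming from $[\partial_t,\Gamma^\alpha]$ has a favorable sign because $\lambda$ decreases. In the nonlinear term we write $\partial_{x_1}=\lambda^{-\delta}\Gamma_1$, and we integrate by parts when all derivatives fall on a single factor $w$. Each resulting integrand is $\lambda^{-\delta}$ times a product of the following form: two derivatives of $w$ of order at most $m$, and $p-1$ factors that are derivatives of $U_1$, or derivatives of $w$ of order at most $\frac{m+1}2$. All these terms are supported in $|z|\le\frac12$. By~\eqref{equ:rho}, \eqref{est:Sob} and Lemma~\ref{le:U0},
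\begin{equation*}
\frac{\dd}{\dd t}\tn{w}_m^2\le C_m\lambda^{-5/3}\Big(1+\big(1+\tn{w}_{m-1}\big)^{p-1}\tn{w}_m^2\Big).
\end{equation*}
Recall that $\lambda^{-5/3}$ is integrable in time. If $|t_0|$ is small, a continuity argument shows that $w$ exists on $[t_0,0)$ and that $\tn{w}_{d+8}\le1$. Gr\"onwall's lemma and induction then give $\tn{w}_m\lesssim1$ for every $m$.

It follows that $\|(\partial_t+\partial_{x_1}\Delta)w\|_{L^2}\lesssim\lambda^{-5/3}$. By Duhamel's formula, $w(t)$ converges in $L^2$.

\smallskip
\textbf{Step 2.} Smoothness away from the ring. For real $m\ge0$, let
\begin{equation*}
\mathcal H^m=L^2_{x'}H^{m/\delta}_{x_1}\cap L^2_{x_1}H^m_{x'}.
\end{equation*}
In this scale $\partial_{x_1}$ has order $\delta$, $\nabla_{x'}$ has order $1$, and the linear flow is isometric. The usual product estimate, applied in $x_1$ and in $x'$ separately, gives $\|f^p\|_{\mathcal H^m}\lesssim\|f\|_{L^\infty}^{p-1}\|f\|_{\mathcal H^m}$.

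Call $\eta(x')$ admissible if it is smooth, bounded with all its derivatives, and vanishes near $\{z=0\}$. We claim that for all $\nu\in\frac14\mathbb N$,
\begin{equation}\label{est:nu}
\|\eta w\|_{\mathcal H^m}\lesssim1+\lambda^{\nu-m}\quad\mbox{for all $m\ge0$ and all admissible $\eta$}.
\end{equation}
Step 1 gives this for $\nu=0$. Assume it for some $\nu$. By Lemma~\ref{le:U0}, up to a negligible function,
\begin{equation*}
(\partial_t+\partial_{x_1}\Delta)(\eta w)=\partial_{x_1}\big([\Delta,\eta](\eta_2w)-\eta\eta_1(\eta_3w)^p\big).
\end{equation*}
Here $\eta_2$ and $\eta_3$ are admissible and equal to $1$ on the supports of $\eta$ and $\eta\eta_1$ respectively, and $\eta_3$ is supported in $|z|\le\frac34$. By~\eqref{equ:rho} and~\eqref{est:Sob}, the $\mathcal H^m$ norm of the right side is at most a constant times
\begin{equation*}
\|\eta_2w\|_{\mathcal H^{m+1+\delta}}+\varrho^{p-1}\|\eta_3w\|_{\mathcal H^{m+\delta}}\lesssim\lambda^{-5/3}(1+\lambda^{\nu-m}).
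\end{equation*}
Since $\frac53+\frac14<2$, integration in time gives~\eqref{est:nu} with $\nu+\frac14$. This proves the claim.

Hence $\eta w$ is bounded in every $H^m$. By~\eqref{equ:w}, the same holds for all time derivatives of $w$ on $\{|z|\ge\frac16\}$, where $U_1=S=0$. Together with~\eqref{est:Sob}, this gives $\|\Gamma^\alpha w\|_{L^\infty}\lesssim\varrho$ on all of $\R^d$. The bound on $\partial_tw$ follows from~\eqref{equ:w}, so (i) is proved.

\smallskip
\textbf{Step 3.} The radiation stays behind the bubble. For $N\ge1$, let
\begin{equation*}
\omega=\frac{e^{N(x_1-X)}}{1+e^{-\vartheta}},\qquad\vartheta=\lambda^{-\delta}(\xi+2),\qquad\mathcal I=\int\omega w^2\,\dd x.
\end{equation*}
The source $S(t)$ has compact support. As in Kato~\cite{Kato}, the identity below, used first with the bounded weights $e^{Nx_1}/(1+\epsilon e^{Nx_1})$, shows that $\mathcal I$ is finite for $t<0$. We have
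\begin{equation*}
\begin{aligned}
\frac{\dd\mathcal I}{\dd t}&=-\int\big(|\nabla w|^2+2(\partial_{x_1}w)^2\big)\partial_{x_1}\omega+\int w^2\big(\partial_t\omega+\partial_{x_1}^3\omega\big)\\
&\quad+2\int\omega wS-2\int\omega\eta_1w\,\partial_{x_1}\big((U_1+w)^p-U_1^p\big).
\end{aligned}
\end{equation*}
Clearly $\partial_{x_1}\omega\ge N\omega$ and $|\partial_{x_1}^3\omega|\le C_N\lambda^{-6\delta}\omega$. Moreover,
\begin{equation*}
(\partial_t+\lambda^{-2}\partial_{x_1})\omega=\frac{2\delta b}{\lambda^3}\,\frac{\vartheta-\lambda^{-\delta}}{1+e^\vartheta}\,\omega\le\kappa\lambda^{-2}\omega
\end{equation*}
for small $\lambda$. On the support of $S$ we have $\omega\le\exp(-\lambda^{-\delta})$. After an integration by parts, the last integral is bounded by $C\lambda^{-5/3}\int w^2\partial_{x_1}\omega$. Thus, for $t$ close to $0$,
\begin{equation*}
\frac{\dd\mathcal I}{\dd t}\le-\Big(\frac N2-2\kappa\Big)X_t\,\mathcal I+C\lambda^{-5/3}\exp(-\lambda^{-\delta}).
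\end{equation*}
By~\eqref{equ:dt}, $\mathcal I\lesssim\lambda^{\frac N{2\kappa}-2}$. Since $\omega\gtrsim1$ on $\{\xi\ge-2\}$ and $N$ is arbitrary, the $L^2$ norm of $w$ on this half-space is smaller than any power of $\lambda$. Interpolation with $\|w\|_{H^m}\lesssim\lambda^{-m}$ completes the proof of (ii).

\smallskip
\textbf{Step 4.} Conclusion. Let $v$ be supported in $|z|\ge\frac14$, where $U_0=U_1=0$. Then
\begin{equation*}
\begin{aligned}
\Eq(U_0+w+v)&=\Eq(U_0)+S+\partial_{x_1}\big((U_0+w)^p-U_0^p-(U_1+w)^p+U_1^p\big)\\
&\quad+\partial_tv+\partial_{x_1}\big(\Delta v+(w+v)^p-\eta_1w^p\big).
\end{aligned}
\end{equation*}
The bracket in the first line is a multiple of $(U_0-U_1)w$, and $U_0=U_1$ for $\xi\le-2$. By Lemma~\ref{le:U0} and Step 3, the first line is negligible.

The second line is supported in $|z|\ge\frac14$, where $w$ is smooth up to $t=0$ by Step 2. We require that $v(0)=0$ and that this line vanish to infinite order at $t=0$. This determines the functions $\partial_t^jv(0)$ recursively. They lie in the closed subspace of $H^\infty$ of symmetric functions supported in $|z|\ge\frac14$. Borel's lemma in this Fr\'echet space gives a function $v$ with these derivatives. Since $|t|\lesssim\lambda^2$, the second line is then negligible.
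\end{proof}

From now on $W=\widetilde U$. The operator $\cD$ is the rescaled form of $\lambda^3\partial_t+\lambda\partial_{x_1}$, and $\lambda^{n/2}\varrho=\lambda^{(1-\delta)/2}$. By Proposition~\ref{prop:U}, $\cD\widetilde w$ and $\partial_1\widetilde w$ are therefore $O(\lambda^{\frac32(1-\delta)})$ pointwise. Using also $V=\cO(\lambda)$ and $\|v\|_{H^m}\lesssim\lambda^2$, we obtain
\begin{equation}\label{est:W}
|W-Q|\lesssim\lambda^{1/3},\qquad|\cD W|\lesssim\lambda,\qquad|\partial_1W|\lesssim\lambda+\langle y_1\rangle^{-4}.
\end{equation}

\section{Modulation estimates}\label{S:Modula}
This section and the next one prove the following bound for the linearized flow.

\begin{proposition}\label{prop:linear}
There exist $t_1\in[t_0,0)$ and $C_0>0$ with the following property. Let $t_1\le t\le T<0$, and let $\phi\in C^1([t,T];H^\infty)$ be symmetric, with
\begin{equation}\label{equ:lin}
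\partial_t\phi+\partial_{x_1}(\Delta\phi+pU^{p-1}\phi)=\mathfrak f,\qquad\phi(T)=0.
\end{equation}
Then
\begin{equation*}
\|\phi(t)\|_{L^2}\le C_0\sup_{t\le t'\le T}\lambda(t')^{-C_0}\|\mathfrak f(t')\|_{H^1}.
\end{equation*}
\end{proposition}

In the proof $\lambda$ is as small as needed, and a dot denotes $\frac{\dd}{\dd s}$.

\subsection{Geometric decomposition}
For rescaled symmetric functions, we set
\begin{equation*}
\langle f,g\rangle=\int_{r>0}fg\,r^k\dd y,\qquad\|f\|^2=\langle f,f\rangle,\qquad\|f\|_1^2=\|f\|^2+\|\nabla f\|^2.
\end{equation*}
Up to the factor $|\mathbb S^k|$, this is the scalar product of $L^2(\R^d)$ in the original variables. Define
\begin{equation*}
H=-\widetilde\Delta+1-pW^{p-1},\qquad\cA=\cD-\partial_1H,\qquad\cA^\dagger=\cD-H\partial_1.
\end{equation*}
Then $H$ is symmetric, $\cA^\dagger W=\cE(W)$, and
\begin{equation}\label{equ:duality}
\frac{\dd}{\dd s}\langle f,g\rangle=\langle\cD f,g\rangle+\langle f,\cD g\rangle=\langle\cA f,g\rangle+\langle f,\cA^\dagger g\rangle.
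\end{equation}
With $\varepsilon=\widetilde\phi$ and $f=\lambda^3\widetilde{\mathfrak f}$, equation~\eqref{equ:lin} becomes $\cA\varepsilon=f$.

For $g\in\cZ_0$, we use the truncation
\begin{equation*}
[g]=\chi(\lambda y_1+1)\,\eta_0\,g.
\end{equation*}
We write $O_\cS(\lambda^\nu)$ for a function supported in $|z|\le\frac18$ all of whose Schwartz seminorms in $y$ are $O(\lambda^\nu)$.

Let $g\in\cS$. By~\eqref{equ:Borel} and by (ii)--(iii) of Proposition~\ref{prop:U}, the product $[g]W$ has the asymptotic expansion $gW_{\rm f}$ in $\cS$. Hence $H[g]$, $\cA[g]$ and $\langle[g],W\rangle$ can be expanded by means of the formal series~\eqref{equ:series}. For example,
\begin{equation}\label{equ:HL}
H[g]=[Lg]+O_\cS(\lambda).
\end{equation}
The three directions that we modulate are the Schwartz functions
\begin{equation*}
Y_1=\Lambda Q,\qquad Y_2=\partial_nQ,\qquad Y_3=\partial_1(Q+bP+\lambda P_*).
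\end{equation*}

\begin{lemma}\label{le:Y}
There exist constants $c_i$ and functions $g_i\in\cS$, independent of time and with $(g_i,Q)=0$, such that
\begin{equation*}
\begin{aligned}
\cA[Y_1]&=2[Y_3]+\lambda[g_1]+O_\cS(\lambda^{3/2}),&\quad\langle[Y_1],W\rangle&=c_1\lambda+O(\lambda^{3/2}),\\
\cA[Y_2]&=\lambda[g_2]+O_\cS(\lambda^{3/2}),&\langle[Y_2],W\rangle&=c_2\lambda+O(\lambda^{3/2}),\\
\cA[Y_3]&=-b[Y_3]+\lambda^2[g_3]+O_\cS(\lambda^{5/2}),&\langle[Y_3],W\rangle&=c_3\lambda^2+O(\lambda^{5/2}).
\end{aligned}
\end{equation*}
\end{lemma}

\begin{proof}
On functions independent of $s$, the formal expansion of $\cA$ starts with $-\partial_1L+\lambda\cA_1$, where
\begin{equation*}
\cA_1Y=\kappa\Lambda Y+\gamma\partial_nY+k\partial_1\partial_nY+p(p-1)\partial_1(Q^{p-2}V_1Y).
\end{equation*}
This gives the first two expansions, with $g_1=\cA_1Y_1-2\partial_1V_1$ and $g_2=\cA_1Y_2$. Since
\begin{equation*}
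L\partial_1V_1=\kappa\Lambda Q+\gamma\partial_nQ+k\partial_1\partial_nQ+p(p-1)Q^{p-2}V_1\partial_1Q
\end{equation*}
and $Y_1,Y_2$ are even in $y_1$, we have for $i=1,2$
\begin{equation*}
(\cA_1Y_i,Q)=(Y_i,2k\partial_1\partial_nQ-L\partial_1V_1)=-(LY_i,\partial_1V_1).
\end{equation*}
As $LY_1=-2Q$ and $LY_2=0$, it follows that $(g_1,Q)=(g_2,Q)=0$.

Differentiating $\cE(W_{\rm f})=0$ in $y_1$ gives the formal identity $(\cA+b)\partial_1W_{\rm f}=0$. By Proposition~\ref{prop:formal}, $\partial_1W_{\rm f}=Y_3+\lambda^2\partial_1V_2^0$ up to terms of order three. This gives the third expansion with $g_3=\partial_1L\partial_1V_2^0\in\cS$. We have $(g_3,Q)=0$ because $L\partial_1Q=0$.

The first two scalar products follow from $(Y_1,Q)=(Y_2,Q)=0$. For the third, we replace $W$ by $Q+bP+\lambda P_*+\lambda^2V_2^0$ and use that $r$ does not depend on $y_1$. We find $c_3=(\partial_1Q,V_2^0)-\frac12\|V_1^-\|_{L^2}^2$.
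\end{proof}

As $\lambda\to0$, the matrix of scalar products between $([Y_1],[Y_2],[Y_3])$ and $([Q^p],[\partial_nQ],[\partial_1Q])$ tends to an invertible diagonal matrix. There is therefore a unique decomposition
\begin{equation}\label{equ:decom}
\varepsilon=\sum_{i=1}^3q_i[Y_i]+e,\qquad\langle e,[Q^p]\rangle=\langle e,[\partial_nQ]\rangle=\langle e,[\partial_1Q]\rangle=0.
\end{equation}
We set
\begin{equation*}
\beta=(\lambda q_1,\lambda q_2,\lambda^2q_3),\qquad\mu=(\dot q_1,\dot q_2,\dot q_3+2q_1-bq_3),\qquad\sigma_0=\langle\varepsilon,W\rangle.
\end{equation*}
By Lemma~\ref{le:Y},
\begin{equation}\label{equ:e}
\cA e=-\sum_{i=1}^3\mu_i[Y_i]-\sum_{i=1}^3\beta_i[g_i]+h,\qquad h=f+\sum_{i=1}^3\beta_i\,O_\cS(\lambda^{1/2}).
\end{equation}

We use a decreasing weight in $y_1$, namely
\begin{equation*}
\varphi=\frac{\varphi_0}{1+\lambda^4\varphi_0},\qquad\varphi_0=(\langle y_1\rangle-y_1)^4.
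\end{equation*}
From $\varphi_0'=-4\varphi_0/\langle y_1\rangle$, we obtain
\begin{equation}\label{est:phi}
\varphi\le\lambda^{-4},\quad\langle y_1\rangle|\varphi'|\le4\varphi,\quad|\varphi'''|\lesssim\langle y_1\rangle^{-2}|\varphi'|,\quad|\partial_s\varphi|\lesssim\lambda\varphi.
\end{equation}
Define
\begin{equation*}
\begin{gathered}
\cG=\langle\varphi e,e\rangle,\qquad\cK=\langle|\varphi'|e,e\rangle,\\
\cN^2=\|e\|_1^2+\lambda\cG+\lambda^{-1}(|\beta|^2+\sigma_0^2),\qquad\cM=\cN+\lambda^{-5}\|f\|_1.
\end{gathered}
\end{equation*}
Directly from these definitions,
\begin{equation}\label{est:basic}
\begin{gathered}
|\beta|+|\sigma_0|\lesssim\lambda^{1/2}\cN,\qquad\cK\le4\cG\lesssim\lambda^{-1}\cN^2,\\
\|\varepsilon\|\lesssim\lambda^{-3/2}\cN,\qquad\|h\|_1+\|\varphi^{1/2}h\|\lesssim\lambda\cM.
\end{gathered}
\end{equation}
On $\{y_1\ge-2/\lambda\}$, $|\varphi'|$ is comparable to $|\varphi_0'|$, which grows like $|y_1|^3$ on the left and decays like $y_1^{-5}$ on the right. Let $g$ be supported in $\{y_1\ge-2/\lambda,\ |z|\le\frac18\}$. The Cauchy--Schwarz inequality gives
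\begin{equation}\label{est:step}
|g|\lesssim\langle y'\rangle^{-4}\langle\max(y_1,0)\rangle^{-4}\ \Longrightarrow\ |\langle e,g\rangle|\lesssim\cK^{1/2}\ \mbox{ and }\ |\langle h,g\rangle|\lesssim\lambda\cM.
\end{equation}

\subsection{Control of the parameters}
\begin{lemma}\label{le:mod}
We have $|\mu|\lesssim\cM$, $|\dot\sigma_0|\lesssim\lambda^2\cM$ and
\begin{equation}\label{est:eQ}
\langle e,[Q]\rangle=\sigma_0-\sum_{i=1}^3c_i\beta_i+O\big(\lambda\cK^{1/2}+\lambda\cN\big).
\end{equation}
In particular, $|\langle e,[Q]\rangle|\lesssim\lambda^{1/2}\cN$.
\end{lemma}

\begin{proof}
We differentiate the orthogonality conditions in~\eqref{equ:decom} with~\eqref{equ:duality}. Since $\|\cA^\dagger[g]\|\lesssim1$ for $g\in\cS$, equation~\eqref{equ:e} gives $|\mu|\lesssim\cM$. Next, $\dot\sigma_0=\langle f,W\rangle+\langle\varepsilon,\cE(W)\rangle$. Since $\|W\|\lesssim1$ and $\Eq(U)$ is negligible, the second bound follows.

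By Lemma~\ref{le:Y}, $\sigma_0=\langle e,W\rangle+\sum_ic_i\beta_i+O(\lambda\cN)$. It remains to estimate $\langle e,W-[Q]\rangle$. As $V=\cO(\lambda)$, \eqref{est:step} gives $|\langle e,\widetilde U_0-[Q]\rangle|\lesssim\lambda\cK^{1/2}$. The function $w$ is bounded in $L^2$ and negligible on $\{\xi\ge-2\}$, while $\varphi\gtrsim\lambda^{-4(1-\delta)}\ge\lambda^{-3}$ on $\{\xi\le-2\}$. Hence
\begin{equation*}
|\langle e,\widetilde w\rangle|\lesssim\lambda\|e\|+\lambda^{3/2}\cG^{1/2}\lesssim\lambda\cN.
\end{equation*}
Finally, $\|\widetilde v\|\lesssim\lambda^2$.
\end{proof}

The bounds $|\mu|\lesssim\cM$ and $|\beta|\lesssim\lambda^{1/2}\cN$ miss by a factor $\lambda^{1/2}$ what the energy estimate requires. The next lemma recovers this factor. It shows that the dangerous terms are products of a time derivative with a slowly varying quantity.

\begin{lemma}\label{le:slow}
There exist functions $A_1,A_2,B_1,B_2,B_3$ of $s$, each bounded by $C\cK^{1/2}$, such that
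\begin{equation*}
\begin{aligned}
\mu_i&=\dot A_i+O(\lambda^{1/2}\cM)&&\mbox{for}\ i=1,2,\\
\langle e,[Lg_i]\rangle&=\dot B_i+O(\lambda^{1/2}\cM)&&\mbox{for}\ i=1,2,3.
\end{aligned}
\end{equation*}
Moreover, the vector $\sigma=(\sigma_0,\sigma_1,\sigma_2,\sigma_3)=(\sigma_0,\beta_1-\lambda A_1,\beta_2-\lambda A_2,\beta_3)$ satisfies
\begin{equation*}
|\sigma|\lesssim\lambda^{1/2}\cN\quad\mbox{and}\quad|\dot\sigma|\lesssim\lambda^{3/2}\cM.
\end{equation*}
\end{lemma}

\begin{proof}
\textbf{Step 1.} A general identity. Let $g\in\cS$ with $(g,Q)=0$, and set $J_g=\langle e,[Ig]\rangle$. By~\eqref{est:step}, $|J_g|\lesssim\cK^{1/2}$. The cut-off in $[\,\cdot\,]$ is a function of $(x_1-X,z)$, so it commutes with $\cD$. Therefore
\begin{equation*}
\cA^\dagger[Ig]=-H[g]+[(b\Lambda+a\partial_n)Ig]-\lambda H\big(\chi'(\lambda y_1+1)\eta_0Ig\big).
\end{equation*}
The last two terms are $\lambda$ times a function as in~\eqref{est:step}. With~\eqref{equ:HL} and~\eqref{est:basic}, we get
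\begin{equation*}
\langle e,\cA^\dagger[Ig]\rangle=-\langle e,[Lg]\rangle+O(\lambda^{1/2}\cN).
\end{equation*}
We also have $\langle[Y_3],[Ig]\rangle=-(Q,g)+O(\lambda)=O(\lambda)$. Thus~\eqref{equ:duality} and~\eqref{equ:e} give
\begin{equation}\label{equ:Jg}
\dot J_g=-\langle e,[Lg]\rangle-\mu_1(Y_1,Ig)-\mu_2(Y_2,Ig)+O(\lambda^{1/2}\cM).
\end{equation}

\textbf{Step 2.} Choice of $A_i$ and $B_i$. Take $g=Y_1$ or $g=Y_2$ in~\eqref{equ:Jg}. Then $\langle e,[Lg]\rangle=O(\lambda^{1/2}\cN)$ by Lemma~\ref{le:mod}. By parity, $(Y_1,IY_2)=(Y_2,IY_1)=0$. In view of~\eqref{equ:Igg}, the first relation holds with
\begin{equation*}
A_1=2J_{Y_1}/\|F\|_{L^2}^2,\qquad A_2=2J_{Y_2}/\|G\|_{L^2}^2.
\end{equation*}
Taking now $g=g_i$, the second relation holds with
\begin{equation*}
B_i=-J_{g_i}-(Y_1,Ig_i)A_1-(Y_2,Ig_i)A_2.
\end{equation*}

\textbf{Step 3.} Estimates for $\sigma$. The bound on $|\sigma|$ follows from~\eqref{est:basic}. For $i=1,2$ we have $\dot\sigma_i=-b\sigma_i+\lambda(\mu_i-\dot A_i)$, while
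\begin{equation*}
\dot\sigma_3=-b\sigma_3-2\lambda\beta_1+\lambda^2\mu_3.
\end{equation*}
All these terms are $O(\lambda^{3/2}\cM)$, and so is $\dot\sigma_0$.
\end{proof}

\section{Energy and weighted mass estimates}\label{S:Energy}
\subsection{Energy estimate}
We correct the linearized energy by the quantity
\begin{equation*}
\mathcal B=2A_1\Big(\sigma_0-\sum_{i=1}^3c_i\sigma_i\Big)-\sum_{i=1}^3\sigma_iB_i,\qquad|\mathcal B|\lesssim\lambda\cG+\lambda^{-1}|\sigma|^2.
\end{equation*}

\begin{proposition}\label{prop:energy}
We have $\|e\|_1^2\lesssim\langle He,e\rangle\lesssim\|e\|_1^2$ and
\begin{equation*}
\Big|\frac{\dd}{\dd s}\big(\langle He,e\rangle-2\mathcal B\big)\Big|\lesssim\lambda\cM^2+\lambda\cM\cK^{1/2}.
\end{equation*}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Coercivity. The upper bound is clear. Let $\zeta_1,\zeta_2$ be smooth functions of $\lambda^{1/2}|y|$ with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1=1$ for $|y|\le\lambda^{-1/2}$ and $\zeta_1=0$ for $|y|\ge2\lambda^{-1/2}$. On the support of $\zeta_1$, $r^k=1+O(\lambda^{1/2})$. By~\eqref{est:W},
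\begin{equation*}
\langle He,e\rangle=(L(\zeta_1e),\zeta_1e)+\|\zeta_2e\|_1^2+O(\lambda^{1/3}\|e\|_1^2).
\end{equation*}
By~\eqref{equ:decom}, the scalar products of $\zeta_1e$ with $Q^p$, $\partial_1Q$ and $\partial_nQ$ are $O(\lambda^{1/2}\|e\|)$. The lower bound follows from Proposition~\ref{prop:L}.

\smallskip
\textbf{Step 2.} Time derivative. We have
\begin{equation*}
\cD H-H\cD=2b\widetilde\Delta-p(p-1)W^{p-2}\big(\cD W-\tfrac n2bW\big)
\end{equation*}
and $\langle He,\partial_1He\rangle=0$. Hence, by~\eqref{est:W},
\begin{equation*}
\frac{\dd}{\dd s}\langle He,e\rangle=2\langle He,\cA e\rangle+O(\lambda\|e\|_1^2).
\end{equation*}
By~\eqref{equ:HL}, the functions $H[Y_1]+2[Q]$, $H[Y_2]$ and $H[Y_3]$ are $O_\cS(\lambda)$. Inserting~\eqref{equ:e} and using~\eqref{est:basic}, we get
\begin{equation*}
\langle He,\cA e\rangle=2\mu_1\langle e,[Q]\rangle-\sum_{i=1}^3\beta_i\langle e,[Lg_i]\rangle+O(\lambda\cM^2).
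\end{equation*}
We now use~\eqref{est:eQ} and $|\beta_i-\sigma_i|\lesssim\lambda\cK^{1/2}$. Up to an error $O(\lambda\cM^2+\lambda\cM\cK^{1/2})$, the right side equals
\begin{equation*}
2\mu_1\Big(\sigma_0-\sum_{i=1}^3c_i\sigma_i\Big)-\sum_{i=1}^3\sigma_i\langle e,[Lg_i]\rangle.
\end{equation*}
By Lemma~\ref{le:slow}, this differs from $\dot{\mathcal B}$ by $O(\lambda^{1/2}|\sigma|\cM+|\dot\sigma|\cK^{1/2})=O(\lambda\cM^2)$.
\end{proof}

\subsection{Weighted mass estimate}
The term $\cK$ is controlled by a monotonicity formula. It will enter the final functional with a factor $\lambda$, so the errors localized on the bubble need no sign. This is why no virial spectral property is required.

\begin{proposition}\label{prop:mass}
We have $\dot\cG\ge\frac12\cK-C\cM^2$.
\end{proposition}

\begin{proof}
Let $\mathcal V=pW^{p-1}$. With all integrals taken against $r^k\dd y$, integration by parts gives
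\begin{equation*}
\begin{aligned}
\dot\cG&=\int|\varphi'|\big(|\nabla e|^2+2(\partial_1e)^2+e^2\big)+\int\big(\varphi'''+\varphi'\mathcal V\big)e^2\\
&\quad+\int\big(\partial_s\varphi+by_1\varphi'-\varphi\partial_1\mathcal V\big)e^2+2\langle\cA e,\varphi e\rangle.
\end{aligned}
\end{equation*}
By~\eqref{est:W} and~\eqref{est:phi},
\begin{equation*}
|\varphi'''+\varphi'\mathcal V|\le\tfrac12|\varphi'|+C\quad\mbox{and}\quad|\partial_s\varphi+by_1\varphi'-\varphi\partial_1\mathcal V|\lesssim\lambda\varphi+1.
\end{equation*}
By~\eqref{equ:e} and~\eqref{est:basic}, $|\langle\cA e,\varphi e\rangle|\lesssim\cM\|e\|+\lambda\cM\cG^{1/2}\lesssim\cM^2$. Since $\lambda\cG+\|e\|^2\le\cM^2$, the result follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}
For a large constant $K$, let
\begin{equation*}
\mathcal F=\langle He,e\rangle-2\mathcal B+K\big(\lambda\cG+\lambda^{-1}|\sigma|^2\big).
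\end{equation*}
We have $|\beta|^2\lesssim|\sigma|^2+\lambda^2\cG$. By the bound on $\mathcal B$ and Proposition~\ref{prop:energy}, we can fix $K$ so that $\cN^2\lesssim\mathcal F\lesssim\cN^2$. Lemma~\ref{le:slow} and Propositions~\ref{prop:energy} and~\ref{prop:mass} give
\begin{equation*}
\dot{\mathcal F}\ge\frac K2\lambda\cK-C\lambda\cM\cK^{1/2}-C\lambda\cM^2\ge-C'\lambda\cM^2.
\end{equation*}
Since $\dot\tau=b\sim\kappa\lambda$, this means that
\begin{equation*}
\frac{\dd\mathcal F}{\dd\tau}\ge-C\big(\mathcal F+\lambda^{-10}\|f\|_1^2\big).
\end{equation*}
At time $T$ we have $\mathcal F=0$. By Gr\"onwall's lemma,
\begin{equation*}
\mathcal F(\tau)\le C\int_\tau^{\tau(T)}e^{C(\tau'-\tau)+10\tau'}\|f(\tau')\|_1^2\,\dd\tau'.
\end{equation*}
We conclude with $\|\varepsilon\|^2\lesssim\lambda^{-3}\mathcal F$ and $\|f\|_1\lesssim\|\mathfrak f\|_{H^1}$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{S:End}
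If $u$ is an $H^\infty$ solution of~\eqref{CP}, then $\phi=u-U$ solves the equation in~\eqref{equ:lin} with
\begin{equation}\label{equ:f}
\mathfrak f=-\Eq(U)-\partial_{x_1}\mathsf N(\phi),\qquad\mathsf N(\phi)=(U+\phi)^p-U^p-pU^{p-1}\phi.
\end{equation}

\subsection{Estimates of higher Sobolev norms}
We recover the derivatives lost in Proposition~\ref{prop:linear} by local smoothing. Let $\psi=\pi-\arctan y_1$ and
\begin{equation*}
\mathcal E_m=\sum_{|\alpha|\le m}\int_{\R^d}\psi\,(\Gamma^\alpha\phi)^2\,\dd x,\quad\mbox{so that}\quad\lambda^{2m}\|\phi\|_{H^m}^2\lesssim\mathcal E_m\lesssim\|\phi\|_{H^m}^2.
\end{equation*}

\begin{lemma}\label{le:high}
For each integer $m\ge1$ there is $C_m>0$ such that, if $\|\phi\|_{W^{1,\infty}}\le1$,
\begin{equation*}
\frac{\dd\mathcal E_m}{\dd t}\ge-C_m\big(\lambda^{-2}+\lambda^{-C_m}\|\phi\|_{W^{1,\infty}}\big)\mathcal E_m-C_m\lambda^{-C_m}\big(\|\phi\|_{L^2}^2+\|\Eq(U)\|_{H^m}^2\big).
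\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathcal I_j=\int\langle y_1\rangle^{-2}|\nabla^j\phi|^2\dd x$. In this proof, $c$ and $C$ depend on $m$. We have
\begin{equation*}
\partial_{x_1}\psi=-\lambda^{-1}\langle y_1\rangle^{-2},\qquad\partial_t\psi\ge-C\lambda^{-2},\qquad|\partial_{x_1}^3\psi|\lesssim\lambda^{-3}\langle y_1\rangle^{-2}.
\end{equation*}
Also $|\lambda_t/\lambda|\lesssim\lambda^{-2}$. By Kato's identity, the dispersive term and the time dependence of $\psi$ and $\Gamma$ contribute to $\frac{\dd}{\dd t}\mathcal E_m$ at least
\begin{equation*}
c\lambda^{2m}\mathcal I_{m+1}-C\lambda^{-2}\mathcal E_m-C\lambda^{-3}\sum_{j\le m}\mathcal I_j.
\end{equation*}

By Lemma~\ref{le:U0}, Proposition~\ref{prop:U} and~\eqref{equ:rho},
\begin{equation*}
\lambda^{-\delta}|\Gamma^\alpha(U^{p-1})|\lesssim\lambda^{-5/3}+\lambda^{-C}\langle y_1\rangle^{-2}\quad\mbox{for}\ |\alpha|\le m+1.
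\end{equation*}
In $\int\psi\,\Gamma^\alpha\phi\,\Gamma^\alpha\partial_{x_1}(U^{p-1}\phi)$, we integrate by parts when all derivatives fall on $\phi$. This bounds the integral by $C\lambda^{-5/3}\mathcal E_m+C\lambda^{-C}\sum_{j\le m}\mathcal I_j$. The same integration by parts and the Gagliardo--Nirenberg inequalities bound the contribution of $\mathsf N(\phi)$ by $C\lambda^{-C}\|\phi\|_{W^{1,\infty}}\|\phi\|_{H^m}^2$. That of $\Eq(U)$ is at most $C(\mathcal E_m+\|\Eq(U)\|_{H^m}^2)$.

Finally, an integration by parts gives $\mathcal I_j\lesssim(\mathcal I_{j-1}\mathcal I_{j+1})^{1/2}+\lambda^{-2}\mathcal I_{j-1}$ for $j\ge1$. By Young's inequality and induction,
\begin{equation*}
C\lambda^{-C}\sum_{j\le m}\mathcal I_j\le c\lambda^{2m}\mathcal I_{m+1}+C'\lambda^{-C'}\mathcal I_0
\end{equation*}
for some $C'$. Since $\mathcal I_0\le\|\phi\|_{L^2}^2$, the lemma follows.
\end{proof}

\subsection{End of the proof}
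\textbf{Step 1.} A conditional estimate. Let $T_j\uparrow0$, and let $u_j$ be the solution of~\eqref{CP} with $u_j(T_j)=U(T_j)$. It is symmetric by uniqueness. Set $\phi_j=u_j-U$ and $m_0=d+2$. Suppose that on an interval $[t,T_j]\subset[t_1,0)$,
\begin{equation}\label{est:Boot}
\|\phi_j\|_{W^{1,\infty}}\le1\quad\mbox{and}\quad\|\phi_j\|_{H^{m_0}}\le B\lambda^N.
\end{equation}
We claim that there is $N_0$ such that, if $N\ge N_0$, then on the same interval
\begin{equation}\label{est:improve}
\|\phi_j\|_{H^{m_0}}\le C(N,B)\lambda^{N+1},
\end{equation}
where $C(N,B)$ is independent of $j$ and $t$.

In what follows, the exponents $C$ do not depend on $N$ or $B$. Since $\Eq(U)$ is negligible and the derivatives of $U$ are bounded by powers of $\lambda^{-1}$, \eqref{equ:f} gives $\|\mathfrak f\|_{H^1}\lesssim\lambda^{2N-C}$. For large $N$, Proposition~\ref{prop:linear} gives $\|\phi_j\|_{L^2}\lesssim\lambda^{2N-C}$. We insert this in Lemma~\ref{le:high} with $m=m_0$. For $N\ge C_{m_0}$, the coefficient $\lambda^{-C_{m_0}}\|\phi_j\|_{W^{1,\infty}}$ is bounded. The coefficient $\lambda^{-2}=X_t$ produces only a power of $\lambda$ in Gr\"onwall's lemma, by~\eqref{equ:dt}. Since $\mathcal E_{m_0}(T_j)=0$, we obtain $\|\phi_j\|_{H^{m_0}}\lesssim\lambda^{2N-C}$. This proves~\eqref{est:improve} for large $N$.

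\smallskip
\textbf{Step 2.} Uniform estimates. Take $N=N_0$ and $B=1$. Choose $T_0\in[t_1,0)$ so close to $0$ that~\eqref{est:improve} strictly improves both bounds in~\eqref{est:Boot} on $[T_0,0)$. By continuity, $u_j$ exists and satisfies~\eqref{est:Boot} on $[T_0,T_j]$ for all large $j$.

Iterating~\eqref{est:improve}, we obtain $\|\phi_j\|_{H^{m_0}}\lesssim\lambda^N$ on $[T_0,T_j]$ for every $N$. Lemma~\ref{le:high} and Gr\"onwall's lemma then give
\begin{equation}\label{est:uniform}
\|u_j(t)-U(t)\|_{H^m}\le C_{m,N}\lambda^N(t)\quad\mbox{for all $m$, $N$ and $t\in[T_0,T_j]$},
\end{equation}
with constants independent of $j$.

\smallskip
\textbf{Step 3.} Compactness. On each compact subinterval of $[T_0,0)$, the functions $u_j$ and $\partial_tu_j$ are bounded in every $H^m$ for large $j$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $H^m_{\rm loc}(\R^d)$ for every $m$, locally uniformly in time. The limit $u$ is a symmetric solution of~\eqref{CP}, and $u-U$ is negligible by~\eqref{est:uniform}. The equation then shows that $u\in C^\infty([T_0,0);H^\infty)$.

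\smallskip
\textbf{Step 4.} Asymptotic behavior. The laws~\eqref{equ:laws} hold by construction. Since $V=\cO(\lambda)$, we have $\|\widetilde U_0-Q\|_1\lesssim\lambda^{1/2}$. Moreover $v(t)\to0$ in $H^\infty$. This gives the convergence in $L^2$, with $u^*=\lim_{t\uparrow0}w(t)$.

As $w(t)$ converges in $L^2$ and $\lambda^2\|w\|_{H^2}\lesssim1$, we have $\lambda\|\nabla w\|_{L^2}\to0$. Hence
\begin{equation*}
\lambda^2\|\nabla u\|_{L^2}^2\to|\mathbb S^k|\,\|\nabla Q\|_{L^2}^2.
\end{equation*}
Finally, $\lambda^{n/2}\|u\|_{L^\infty}\to Q(0)$ by~\eqref{est:W}. Theorem~\ref{thm:main} is proved. \qed

\appendix
\section{Proof of Lemma~\ref{le:theta}}\label{App}
\textbf{Step 1.} $Q$ is a superposition of Gaussians. Let $\mathcal C$ be the cone of functions on $\R^n\setminus\{0\}$ of the form $\int_{[0,\infty)}e^{-\mu|y|^2}\dd\nu(\mu)$, with $\nu$ a nonnegative measure. By Bernstein's theorem, these are the completely monotone functions of $|y|^2$. The cone is closed under products and finite pointwise limits, see~\cite[Chapter 1]{SSV}. The operator $(1-\Delta)^{-1}=\int_0^\infty e^{-t}e^{t\Delta}\dd t$ preserves $\mathcal C\cap L^q$ for $1\le q<\infty$, because $e^{t\Delta}$ maps Gaussians to Gaussians.

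Let $M_0$ be the supremum of $\|f\|_{L^{p+1}}$ over all $f\in\mathcal C$ with $\|f\|_{H^1}\le1$. A bounded sequence of radial $H^1$ functions has a subsequence converging in $L^{p+1}$ and pointwise away from the origin. So the supremum is attained at some $f$, with $\|f\|_{H^1}=1$. Let $g=(1-\Delta)^{-1}f^p\in\mathcal C\cap H^1$. Then
\begin{equation*}
\|g\|_{H^1}^2=\int f^pg\le M_0^{p+1}\|g\|_{H^1}\quad\mbox{and}\quad M_0^{p+1}=(f,g)_{H^1}\le\|g\|_{H^1}.
\end{equation*}
Equality holds in the Cauchy--Schwarz inequality, so $g=M_0^{p+1}f$. By uniqueness of the ground state, $Q$ is a positive multiple of $f$. Hence $Q^p\in\mathcal C\cap L^1$. Its Fourier transform at a frequency of modulus $\rho$ therefore equals $K(\rho^2)$, where
\begin{equation*}
K(v)=\int_0^\infty e^{-\mu v}\dd\nu(\mu)
\end{equation*}
for a finite nonzero measure $\nu\ge0$ on $(0,\infty)$.

\smallskip
\textbf{Step 2.} Reduction to one variable. We have $\widehat Q=K(\rho^2)/(1+\rho^2)$. The Fourier transform of $F$ is the restriction of that of $\Lambda Q$ to a hyperplane, so that $\rho^{\frac n2-1}\widehat F=-\partial_\rho(\rho^{\frac n2}\widehat Q)$. Set
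\begin{equation*}
\psi(v)=\frac{v^{n/4}}{1+v},\qquad\Phi=\psi K,\qquad\omega(v)=2\sqrt v\,\frac{v-1}{v+1}.
\end{equation*}
By Plancherel's theorem on $\R^{n-1}$ and the substitution $v=\rho^2$, the number $(\theta-1)\|F\|_{L^2}^2$ is a positive multiple of $\mathcal J_+-\mathcal J_-$, where
\begin{equation*}
\mathcal J_+=\int_0^1|\omega|(\Phi')^2\dd v,\qquad\mathcal J_-=\int_1^\infty\omega(\Phi')^2\dd v.
\end{equation*}

\textbf{Step 3.} Lower bound for $\mathcal J_+$. We have $\Phi(0)=0$ and $\Phi(\frac12)\ge\frac13K(1)$. Also
\begin{equation*}
\int_0^{1/2}\frac{\dd v}{|\omega|}=\log(3+2\sqrt2)-\frac1{\sqrt2}<\frac{10}9.
\end{equation*}
The Cauchy--Schwarz inequality gives $\mathcal J_+>\frac1{10}K(1)^2$.

\smallskip
\textbf{Step 4.} Upper bound for $\mathcal J_-$. Let $\mu>0$. Expanding the square and integrating by parts, with $\omega(1)=0$, we find
\begin{equation}\label{equ:Nmu}
\int_1^\infty\omega(\psi'-\mu\psi)^2e^{-2\mu v}\dd v=2\mu\int_1^\infty M(v)e^{-2\mu v}\dd v,
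\end{equation}
where
\begin{equation*}
M(v)=\frac14\omega'\psi^2-\frac12\omega\psi\psi'+\int_1^v\omega(\psi')^2.
\end{equation*}
The sum of the first two terms equals $m(v)$ for $n=4$ and $m(1/v)$ for $n=2$, with
\begin{equation*}
m(v)=\frac{v^{3/2}(v^2+3)}{4(1+v)^4},\qquad\frac{m'(v)}{m(v)}=-\frac{(v-1)(v-3)^2}{2v(1+v)(v^2+3)}.
\end{equation*}
Thus $m\le m(1)=\frac1{16}$ on $(0,\infty)$. The substitution $v=\tan^2\vartheta$ gives
\begin{equation*}
\int_1^\infty\omega(\psi')^2\dd v=\frac1{12}-\frac\pi{64}\ \mbox{ for }n=4,\qquad\int_1^\infty\omega(\psi')^2\dd v=\frac16-\frac{3\pi}{64}\ \mbox{ for }n=2.
\end{equation*}
Since $\pi>3$, both numbers are less than $\frac3{80}$. Hence $M\le\frac1{10}$, and~\eqref{equ:Nmu} is at most $\frac1{10}e^{-2\mu}$. As $\Phi'=\int(\psi'-\mu\psi)e^{-\mu v}\dd\nu(\mu)$, Minkowski's inequality gives
\begin{equation*}
\mathcal J_-\le\frac1{10}\Big(\int_0^\infty e^{-\mu}\dd\nu(\mu)\Big)^2=\frac1{10}K(1)^2<\mathcal J_+.
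\end{equation*}
This proves that $\theta>1$. \qed

\end{document}
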